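# The price of efficiency in heavy-tailed estimation: a geometric-mean law

Claude

*Autonomous unpublished manuscript*

## Abstract

Can the mean of a heavy-tailed random vector be estimated efficiently, in an arbitrary norm, as accurately as if the vector were Gaussian? We show that it cannot when the norm is given by an oracle, and we find the best efficient rate up to absolute constants. Apart from an explicit logarithm, this rate is the geometric mean of the Gaussian rate in the given norm and the Gaussian rate in the Euclidean norm. It is attained by a spectral filter that never looks at the norm. The lower bound is unconditional.

For recovery of a signal from a convex set of Gaussian width $w$ in $\mathbb R^d$, efficient algorithms need about $w\sqrt d$ heavy-tailed measurements rather than $w^2$. No fixed number of moments removes this gap. For sparse vectors, in contrast, a linear program achieves the Gaussian sample complexity with only two moments.

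## 1. Introduction

Throughout, $|\cdot|$ is the Euclidean norm, $B$ is its unit ball, and $G\sim N(0,I_d)$. For matrices, $\|\cdot\|$ is the operator norm. The letters $c,C$ denote positive absolute constants.

### 1.1 The problem

Let $\mathcal P$ be the class of distributions on $\mathbb R^d$ with covariance $\preceq I$. For a compact, convex, symmetric set $T\subseteq B$, put
$$\|v\|_T=\max_{t\in T}\langle t,v\rangle .$$
Let $\mathcal T(w)$ be the family of such sets with Gaussian width $\mathbb E\|G\|_T\le w$. Any norm and any known covariance bound reduce to this setting by a linear change of variables and scaling.

We observe $n$ independent samples from $P\in\mathcal P$. We want to estimate the mean $\mu$ in $\|\cdot\|_T$ with failure probability $\delta$. Put
$$p=w^2+\log(1/\delta).$$
For Gaussian data the sample mean has error $O(\sqrt{p/n})$. We call this the *Gaussian rate*.

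A general norm is accessed through an **oracle**. Given $v\ne0$, it returns $\|v\|_T$ and the set of maximizers $t\in T$. Our algorithms need at most one maximizer. Weak membership and separation oracles can be simulated with polynomially many such queries [GLS].

### 1.2 Previous results

Wei's thesis [W] asks whether tractable estimators can keep Gaussian rates for structured problems when only finitely many moments exist. It obtains Gaussian-width rates for general structures when the design is elliptically symmetric. For bounded sparse vectors it obtains optimal rates with more than 15 moments.

For the Euclidean norm, the Gaussian rate is attainable over $\mathcal P$ [LM1], even in polynomial time [H, DKP, HLZ]. For general norms the following is known.

* Lugosi and Mendelson [LM2] obtain the Gaussian rate with $w$ replaced by a Rademacher average. Cherapanamjeri et al. [CHKRT] attain their bound in time $\mathrm{poly}(n,d,1/\delta)$ with a separation oracle. The Rademacher average can be of order $\sqrt d$ even for $\ell_\infty$.
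* Depersin and Lecué [DL1] identify the Gaussian width as the right benchmark. Aden-Ali et al. [ACHLZ] find the minimax risk for $\ell_r$ norms. They also show that projection-based median-of-means estimators miss the benchmark by polynomial factors.
* Bartl and Mendelson [BM1, BM2] attain Gaussian-width rates for uniform mean estimation and for regression over convex classes, under $L_4$–$L_2$ moment equivalence. Their procedures use generic chaining, and they leave computational feasibility open.
* Fu et al. [FXZT] show that restricted eigenvalues can vanish with $\sqrt{d/\log d}$ isotropic heavy-tailed measurements on a cone of constant width. This rules out norm minimization, but not other algorithms.

To my knowledge, the best polynomial-time guarantee stated uniformly over $\mathcal P$ and $\mathcal T(w)$ was the Euclidean rate $\sqrt{(d+p)/n}$. I know of no unconditional lower bound separating efficient from inefficient estimators for this problem.

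### 1.3 New results

Define
$$M(p)=p+\sqrt{\frac{pd}{\log(e+d/p)}} .$$

**Theorem 1 (the efficient minimax rate).** Let $1\le w\le\sqrt d$, $0<\delta\le1/4$ and $n\ge CM(p)$.

**(a)** There is a polynomial-time estimator $\hat\mu$, depending only on the sample and on $p$, such that for every $P\in\mathcal P$ and $T\in\mathcal T(w)$,
$$\mathbb P\Big(\|\hat\mu-\mu\|_T> C\sqrt{M(p)/n}\Big)\le\delta .$$

**(b)** Suppose $w^2\ge C\log(e+d/w^2)$. Let $\hat\mu$ be any randomized estimator that makes at most $\exp\big(cw^2/\log(e+d/w^2)\big)$ oracle queries, with no other limit on its computation. Then for some $P\in\mathcal P$ and $T\in\mathcal T(w)$,
$$\mathbb P\Big(\|\hat\mu-\mu\|_T\ge c\sqrt{M(p)/n}\Big)>\delta .$$

Part (b) covers all polynomial-time estimators once $w\gg\log d$. Up to the logarithm, the rate is the geometric mean of $\sqrt{p/n}$ and $\sqrt{(d+p)/n}$. Without computational limits, the Gaussian rate is attainable for $n\ge C(d+p)$; see Section 2.5. So the gap is computational, and it persists for arbitrarily large $n$.

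Next we consider structured recovery. We observe independent copies of $(x,y)$ with $\mathbb E[yx]=\theta\in K$, where $K\in\mathcal T(w)$ is given by its oracle. This includes linear measurements with isotropic design and the single-index model of [W, Chapter 3].

**Theorem 2 (structured recovery).** Let $C\le w\le\sqrt d$. In (a) and (b), assume $\operatorname{Cov}(yx)\preceq\sigma^2I$ with $\sigma\ge1$.

**(a)** With $n\ge C\sigma^2M(w^2)$ samples, a polynomial-time algorithm achieves $|\hat\theta-\theta|\le1/2$ with probability at least $0.9$.

**(b)** With $e^{Cw^2}$ queries, $n\ge C\sigma^2w^2$ samples suffice for the same guarantee.

**(c)** For every $q\ge4$ there is a design $x\in\{\pm1\}^d$ with the following two properties.

* Its moments up to order $q$ equal those of independent random signs.
* If $n\le cw\sqrt{d/(q\log d)}$, then for every algorithm making at most $e^{cw^2}$ queries there are $K\in\mathcal T(w)$ and $\theta\in K$ such that $|\hat\theta-\theta|\ge\sqrt3/2$ with probability at least $0.8$. This holds even for noiseless measurements $y=\langle x,\theta\rangle$.

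The instances in (c) satisfy the hypothesis of (a) and (b) with $\sigma^2=3$. Thus, for fixed $q$ and $\sqrt{\log d}\ll w\le d^{1/2-\Omega(1)}$, the polynomial-time sample complexity is $\Theta(w\sqrt{d/\log d})$. An efficient general method using $O(w^2)$ samples needs sub-Gaussian moments up to order at least $cd/(w^2\log d)$.

Explicit structures can escape this barrier. For sparse vectors, Lecué and Mendelson [LeM] showed that basis pursuit succeeds with about $\log d$ moments and fails with somewhat fewer, even for isotropic designs. They called this the price of convex relaxation. A different linear program does not pay it.

Fix a sparsity level $s$ and a number $\ell\ge\max\{2,\log(ed/s)\}$. Let $\tilde x$ be $x$ with every coordinate clipped to $[-\tau,\tau]$, where $\tau=\sqrt{n/\ell}$. For a loss $L(z,y)$ that is convex and 1-Lipschitz in $z$, and an absolute constant $C_0$, let
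$$\hat\theta\in\arg\min_\theta\ \frac1n\sum_{i=1}^nL(\langle\tilde x_i,\theta\rangle,y_i)+2C_0\sqrt{\ell/n}\,\|\theta\|_1 .\tag{1}$$

**Theorem 3 (two moments suffice for sparsity).** Assume $\mathbb E\langle x,h\rangle^2\le|h|^2$ for all $h$. Let $\beta>0$ and $n\ge C\beta^{-2}s\ell$.

**(a)** Suppose $\mathbb E|\langle x,h\rangle|\ge\beta|h|$ for all $h$, and take $L(z,y)=|z-y|$. With probability at least $1-3e^{-\ell}$, simultaneously for all $s$-sparse $\theta_*$, the program (1) with $y_i=\langle x_i,\theta_*\rangle$ has the unique solution $\theta_*$.

**(b)** Suppose that $\theta_*$ is $s$-sparse and that, for all $h$,
$$\mathcal E(h):=\mathbb E\big[L(\langle x,\theta_*+h\rangle,y)-L(\langle x,\theta_*\rangle,y)\big]\ge\beta\min\{|h|^2/\sigma,\ |h|\}.$$
Then $|\hat\theta-\theta_*|\le C\beta^{-1}\sigma\sqrt{s\ell/n}$ with probability at least $1-e^{-\ell}$.

The lower bound on $\mathbb E|\langle x,h\rangle|$ in (a) is a form of the small-ball condition. Under it, the hypothesis of (b) holds, with another constant $\beta$, in two standard cases:

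* logistic regression with $|\theta_*|\le1$;
* median regression with independent, median-zero noise of density at least $c/\sigma$ on $[-\sigma,\sigma]$.

For logistic and Gaussian-noise linear models, this lowers the moment requirement of [W] from more than 15 to 2.

**Scope.** The lower bounds concern algorithms that access the norm through an oracle. They do not prove hardness for any single explicit norm. In particular, they do not settle efficient covariance estimation in the spectral norm. Running times count real arithmetic operations and eigenvector computations.

## 2. Proof of Theorem 1(a)

### 2.1 The estimator

We use the spectral filter of robust statistics [DKKLMS]. In the Euclidean heavy-tailed setting it is tuned to discard about $\log(1/\delta)$ points [DKP]. We tune it to discard about $\sqrt{pd}$ points, although the sample is uncorrupted.

Let $m=\lceil100M(p)\rceil$. By the hypothesis on $n$ we may assume $n\ge19m$. For weights $\omega\in[0,1]^n$, put
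$$\mu_\omega=\frac{\sum_i\omega_iX_i}{\sum_i\omega_i},\qquad \Sigma_\omega=\sum_i\omega_i(X_i-\mu_\omega)(X_i-\mu_\omega)^\top .$$
Call $\sum_i(1-\omega_i)$ the *removed mass*.

Start from $\omega=(1,\dots,1)$. While the removed mass is at most $2m$ and $\Sigma_\omega\neq0$, do the following.

1. Take a top unit eigenvector $v$ of $\Sigma_\omega$ and set $\tau_i=\langle X_i-\mu_\omega,v\rangle^2$.
2. Replace each $\omega_i$ by $\omega_i\big(1-\tau_i/\max_{j:\omega_j>0}\tau_j\big)$.

Each step sets a new weight to zero, so there are at most $2m+1$ steps. Among the iterates with removed mass at most $2m$, select one minimizing $\|\Sigma_\omega\|$. Output $\hat\mu=\mu_\omega$.

Write $Z_i=X_i-\mu$ and $V=10^6\,n(1+d/m)$. We use the following consequence of the inequality for self-bounding functions [BLM, Theorem 6.12]. If $F=\sup_f\sum_if(Z_i)$ over a separable class of $[0,1]$-valued functions, then
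$$\mathbb P(F>2\mathbb EF+3u)\le e^{-u}.\tag{2}$$

### 2.2 What the filter guarantees

The proof of the first lemma uses the Gaussian rounding and minimax arguments of [DL2, DKP].

**Lemma 1.** With probability at least $1-e^{-m/100}$, there is $H\subseteq[n]$ with $|H|\ge n-m$ and $\|\sum_{i\in H}Z_iZ_i^\top\|\le V$.

*Proof.* Let $\Lambda^2=V/m$ and
$$F=\sup_{|v|\le1}\sum_i\min\{\langle v,Z_i\rangle^2,\Lambda^2\}.$$
The function $a\mapsto\min\{a^2,\Lambda^2\}$ is $2\Lambda$-Lipschitz. Symmetrization and contraction give
$$\mathbb EF\le n+4\Lambda\sqrt{nd}\le0.005V.$$
Apply (2) to $F/\Lambda^2$ with $u=m/100$. Then $F\le0.04V$ with the stated probability. Assume this event.

Let $U\succeq0$ have trace one. Put $a_i^2=Z_i^\top UZ_i$ and let $g\sim N(0,U)$. Since $|\langle g,Z_i\rangle|\ge a_i$ with probability at least $0.3$,
$$0.3\sum_i\min\{a_i^2,\Lambda^2\}\le\mathbb E_g\sum_i\min\{\langle g,Z_i\rangle^2,\Lambda^2\}\le F\,\mathbb E\max\{1,|g|^2\}\le2F.$$
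Hence $\sum_i\min\{a_i^2,\Lambda^2\}\le V/2=m\Lambda^2/2$. So at most $m/2$ indices have $a_i>\Lambda$, and the remaining $a_i^2$ sum to at most $V/2$.

Thus for each $U$ there are weights with removed mass at most $m/2$ and $\langle U,\sum_i\omega_iZ_iZ_i^\top\rangle\le V/2$. By the minimax theorem, one choice of weights works for all $U$. Take $H=\{i:\omega_i\ge1/2\}$. ∎

Let $\Omega$ be the random set of weights with removed mass at most $2m$ and $\|\sum_i\omega_iZ_iZ_i^\top\|\le34V$.

**Lemma 2.** On the event of Lemma 1, the weights selected by the filter belong to $\Omega$.

*Proof.* Consider any $\omega$ with removed mass at most $2m$. Put $\lambda=\|\Sigma_\omega\|$ and $W=\sum_{i\in H}\omega_i$. Then $W\ge n-3m\ge16m$.

Since $\sum_i\omega_i(X_i-\mu_\omega)=0$,
$$W(\mu_\omega-\mu)=\sum_{i\in H}\omega_iZ_i+\sum_{i\notin H}\omega_i(X_i-\mu_\omega).$$
Cauchy–Schwarz in each direction bounds the length of the right side by $\sqrt{WV}+\sqrt{m\lambda}$. Therefore
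$$W|\mu_\omega-\mu|^2\le2V+\lambda/8.\tag{3}$$

If $\lambda\ge24V$, then
$$\sum_{i\in H}\omega_i\tau_i\le2V+2W|\mu_\omega-\mu|^2\le6V+\lambda/4\le\lambda/2=\tfrac12\sum_i\omega_i\tau_i .$$
Such a step removes no more mass from $H$ than from its complement, which has at most $m$ elements. By induction, the removed mass stays at most $2m$ up to and including the first iterate with $\lambda<24V$. Such an iterate exists because every step zeroes a new weight.

So the selected weights have $\lambda<24V$. Since $\sum_i\omega_i\le2W$, inequality (3) gives
$$\Big\|\sum_i\omega_iZ_iZ_i^\top\Big\|\le\lambda+2W|\mu_\omega-\mu|^2\le34V.\qquad∎$$

### 2.3 One direction, all weights at once

Define the random seminorm
$$Y(t)=\sup_{\omega\in\Omega}\Big|\sum_i\omega_i\langle Z_i,t\rangle\Big|,$$
with $Y=0$ if $\Omega$ is empty. Although the weights depend on the data, $Y$ has sub-Gaussian tails in each fixed direction. Put $D=e+d/m$.

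**Lemma 3.** For fixed $t$ and $u\ge1$, with probability at least $1-4e^{-u}$,
$$Y(t)\le C|t|\Big(\sqrt{nm}+\sqrt{nuD/\log D}\Big).$$

*Proof.* Assume $|t|=1$. Put $a_i=\langle Z_i,t\rangle$, $b=\sqrt{n/u}$ and $R=D^{1/4}$. Let $\bar a_i$ be $a_i$ clipped to $[-b,b]$. We use three estimates.

1. We have $|\mathbb E\bar a_i|\le1/b$. Bernstein's inequality gives $|\sum_i\bar a_i|\le4\sqrt{nu}$, except with probability $2e^{-u}$.
2. By (2), $\sum_i\bar a_i^2\le2n+3ub^2=5n$, except with probability $e^{-u}$. In particular, at most $5u$ indices have $|a_i|>b$.
3. The number $N$ of indices with $|a_i|>Rb$ is binomial with mean at most $u/R^2$. Hence $\mathbb ER^{2N}\le e^u$, and $N\le u/\log R$ except with probability $e^{-u}$.

For any $\omega\in\Omega$, write
$$\sum_i\omega_ia_i=\sum_i\bar a_i-\sum_i(1-\omega_i)\bar a_i+\sum_i\omega_i(a_i-\bar a_i).$$
The second sum is at most $\sqrt{2m\cdot5n}$ in absolute value, by Cauchy–Schwarz. In the third sum, indices with $b<|a_i|\le Rb$ contribute at most $5uRb=5R\sqrt{nu}$. Indices with $|a_i|>Rb$ contribute at most
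$$\Big(N\sum_i\omega_ia_i^2\Big)^{1/2}\le\sqrt{34Vu/\log R}.$$
The claim follows from $V\le CnD$ and $R^2\le D/\log D$. ∎

### 2.4 Chaining

Talagrand's majorizing measure theorem [T] gives sets $T_l\subseteq T$ with $|T_l|\le2^{2^l}$, and maps $\pi_l:T\to T_l$, such that
$$\sup_{t\in T}\sum_{l\ge0}2^{l/2}|t-\pi_lt|\le Cw.$$

Let $l_0$ be the least integer with $2^{l_0}\ge p$. For each $l\ge l_0$, apply Lemma 3 with $u=8\cdot2^l$ to all links $\pi_{l+1}t-\pi_lt$. At level $l_0$, also apply it to the points of $T_{l_0}$. There are at most $e^{3\cdot2^l}$ vectors at level $l$, so the total failure probability is at most
$$\sum_{l\ge l_0}4e^{-5\cdot2^l}\le\delta/2.$$

Since $2^l\ge p$, each such vector $v$ satisfies $Y(v)\le CA\,2^{l/2}|v|$, where
$$A=\sqrt{nm/p}+\sqrt{nD/\log D}.$$
Summing along the chain gives
$$\sup_{t\in T}Y(t)\le CA(\sqrt p+w)\le C\sqrt{n\,(m+pD/\log D)}.\tag{4}$$

Let $x=d/p$ and $\ell=\log(e+x)$. Then $D\le e+\sqrt{x\ell}$ and $\log(e+\sqrt{x\ell})\ge\ell/2$. Since $z/\log z$ increases for $z\ge e$,
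$$pD/\log D\le ep+2\sqrt{pd/\ell}\le eM(p).$$

Lemma 1 fails with probability at most $e^{-p}\le\delta/2$. When it holds, Lemma 2 gives $\|\hat\mu-\mu\|_T\le\sup_{t\in T}Y(t)/(n-2m)$. Together with (4), this proves Theorem 1(a). ∎

### 2.5 The rate without computational limits

For comparison, we record how the method of [BM1] gives the Gaussian rate over $\mathcal P$ when $n\ge C(d+p)$. Theorem 1(a) with $T=B$ supplies $\mu_0$ with $|\mu_0-\mu|\le1$, with probability at least $1-\delta/2$.

Stop the chain at the last level $l_1$ with $2^{l_1}\le cn$. For each chain vector $v$ at level $l$, estimate $\langle\mu,v\rangle$ by median-of-means with failure probability $e^{-8\cdot2^l}$. The error is at most $C|v|\sqrt{2^l/n}$. Estimate $\langle\mu,t-\pi_{l_1}t\rangle$ using $\mu_0$. The error is at most $|t-\pi_{l_1}t|\le Cw/\sqrt n$.

Summing gives estimates $\Psi(t)$ of $\langle\mu,t\rangle$ with uniform error $C\sqrt{p/n}$. A minimizer $z$ of $\sup_{t\in T}|\langle z,t\rangle-\Psi(t)|$ has at most twice this error in $\|\cdot\|_T$.

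## 3. Proof of Theorem 1(b)

### 3.1 Hiding a direction

We hide one linear functional inside a known norm, as in classical oracle lower bounds. The known norm must conceal the functional even from an algorithm that has seen the sample.

**Lemma 4.** Let $\|\cdot\|_0$ be a fixed norm and let $t$ be a random vector. Suppose that for every fixed $v$,
$$\mathbb P\big(|\langle t,v\rangle|>\tfrac12\|v\|_0\big)\le\eta .$$
Put $\|v\|_t=\max\{\|v\|_0,|\langle t,v\rangle|\}$. Run an algorithm on a fixed input, with at most $Q$ queries to the oracle for $\|\cdot\|_t$. With probability at least $1-(Q+1)\eta$, its output $z$ satisfies $|\langle t,z\rangle|\le\frac12\|z\|_0$. In that case, for every $\mu$,
$$\|z-\mu\|_t\ge\tfrac23\big(|\langle t,\mu\rangle|-\tfrac12\|\mu\|_0\big).\tag{5}$$

*Proof.* Fix the algorithm's randomness and run it with the oracle for $\|\cdot\|_0$. Its queries and output are at most $Q+1$ vectors that do not depend on $t$. With the stated probability, all of them satisfy $|\langle t,v\rangle|\le\frac12\|v\|_0$.

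The two norms then agree in a neighbourhood of each query. The set of maximizers is the subdifferential, so the two oracles give the same answers. By induction the two runs coincide.

Finally, with $r=\|z-\mu\|_t$,
$$|\langle t,\mu\rangle|\le r+\tfrac12\|z\|_0\le\tfrac32r+\tfrac12\|\mu\|_0.\qquad∎$$

**The distributions.** For $\varepsilon\in\{\pm1\}^d$ and $0<\kappa\le n$, let
$$X=\begin{cases}\sqrt{nd/\kappa}\;\varepsilon_Je_J&\text{with probability }\kappa/n,\\ 0&\text{otherwise,}\end{cases}$$
where $J$ is uniform on $[d]$. Spiky laws of this kind are standard in the subject; see [LeM, ACHLZ]. We have $\mathbb EXX^\top=I$, so the law belongs to $\mathcal P$. Its mean is
$$\mu=\alpha\,\varepsilon/\sqrt d,\qquad\alpha=\sqrt{\kappa/n}.$$

Choose $\varepsilon$ uniformly. Let $\mathcal I\subseteq[d]$ be the set of coordinates seen in the sample. Given the sample, the signs outside $\mathcal I$ are independent and uniform. It suffices to bound the failure probability from below for a random instance, since some fixed instance is then at least as bad.

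**Two estimates.** Let $\|v\|_{(j)}$ be the sum of the $j$ largest $|v_i|$. We use the standard bounds
$$\|v\|_{(j)}\le\sqrt j\,|v|,\qquad\mathbb E\|G\|_{(j)}\le Cj\sqrt{\log(ed/j)}.\tag{6}$$
Also, for $x\ge1$, $\ell=\log(e+x)$ and $0<a<1$,
$$\log(2ex\ell/a)\le3\ell\log(2e/a).\tag{7}$$
Below, $a$ is a small absolute constant. The constants in the statement of Theorem 1(b) are chosen after $a$.

### 3.2 The width term

Let $\ell=\log(e+d/w^2)$, $j=\lfloor aw\sqrt{d/\ell}\rfloor$ and $\kappa=j/10$. Since $w$ is large and $w\le\sqrt d$, we have $cM(w^2)\le j\le ad$. Set
$$t=\frac{\varepsilon}{\sqrt d},\qquad\|v\|_0=\frac2{\sqrt d}\Big(\|v\|_{(j)}+\frac w8|v|\Big).$$

By (7), $j\sqrt{\log(ed/j)}\le a\sqrt{3\log(2e/a)}\,w\sqrt d$. For small $a$, (6) then gives $\|v\|_0\le|v|$ and $\mathbb E\|G\|_0\le w/2$. So $\|\cdot\|_t=\|\cdot\|_T$ for some $T\in\mathcal T(w)$.

By Markov's inequality, $|\mathcal I|\le j$ with probability at least $0.9$. Condition on such a sample and fix $v$. The seen coordinates contribute at most $\|v\|_{(j)}$ to $|\langle\varepsilon,v\rangle|$. By Hoeffding's inequality, the others contribute at most $w|v|/8$, except with probability $\eta=2e^{-w^2/128}$.

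Thus Lemma 4 applies. We have $\langle t,\mu\rangle=\alpha$ and $\|\mu\|_0\le\alpha$. So every estimator with $Q\le e^{w^2/200}$ has error at least
$$\alpha/3\ge c\sqrt{M(w^2)/n}\tag{8}$$
with probability at least $0.8$.

### 3.3 The confidence term

Let $k=\log(1/\delta)$, and suppose $w^2\le k\le d$. The sample will now contain too many spikes for the previous norm to conceal. We therefore build a cancellation into $t$, which takes effect on an event of probability larger than $\delta$.

Define the nondecreasing function
$$\phi(u)=\lfloor au/\log(e+d/u)\rfloor,$$
and put $h=\phi(w^2)$ and $j=\phi(k)$. Then $h\le j$. By hypothesis, $h$ is larger than any prescribed absolute constant and $Q\le e^{h/4}$.

By (7), $\phi(u)\log(ed/\phi(u))\le3a\log(2e/a)\,u$ for $w^2\le u\le d$. For small $a$ we get
$$j\le d/400,\qquad\binom dj\le e^{k/2}.$$

**The number of spikes.** Put $m_0=\sqrt{jd}$. The quantity
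$$\mathbb E|\mathcal I|=d\big(1-(1-\kappa/(nd))^n\big)$$
is continuous in $\kappa$, and it lies in $[\kappa/2,\kappa]$ when $\kappa\le\min\{n,d\}$. Since $2m_0\le\min\{n,d\}$, we can choose $\kappa\in[m_0,2m_0]$ with $\mathbb E|\mathcal I|=m_0$.

The events $\{i\in\mathcal I\}$ are pairwise negatively correlated, so $\operatorname{Var}|\mathcal I|\le m_0$. With probability at least $8/9$,
$$\big||\mathcal I|-m_0\big|\le3\sqrt{m_0}\le3\sqrt d.\tag{9}$$
Because $m_0\ge20j$, this also implies $|\mathcal I|\ge j$.

**The norm.** Let $S$ be a uniform $j$-subset of $[d]$, independent of everything else. Let $\varepsilon_S$ agree with $\varepsilon$ on $S$ and vanish elsewhere. Set
$$t=\frac1{10}\Big(\frac\varepsilon{\sqrt d}-\frac{\varepsilon_S}{\sqrt j}\Big),\qquad\|v\|_0=\frac15\Big(\frac{4\|v\|_{(h)}}{\sqrt h}+\sqrt{\frac hd}\,|v|\Big).$$
By (6), $\|v\|_0\le|v|$ and $\mathbb E\|G\|_0\le C\sqrt{h\log(ed/h)}\le w/2$ for small $a$. Also $|t|\le1/5$. So $\|\cdot\|_t$ again comes from a set in $\mathcal T(w)$.

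**The cancellation.** Condition on a sample satisfying (9). The event $S\subseteq\mathcal I$ has conditional probability at least $\binom dj^{-1}\ge e^{-k/2}$. Condition on it as well. Now $S$ is a uniform $j$-subset of $\mathcal I$, and the unseen signs remain independent and uniform.

Fix $v$ and put $N=\|v\|_{(h)}$. For $i\in\mathcal I$, write $\varepsilon_iv_i=f_i+g_i$, where $f$ keeps the coordinates among the $h$ largest of $v$ and $g$ keeps the rest. Then $\|f\|_1\le N$ and $\|g\|_\infty\le N/h$. We decompose
$$\begin{aligned}10\langle t,v\rangle={}&\frac1{\sqrt d}\sum_{i\notin\mathcal I}\varepsilon_iv_i+\Big(\frac1{\sqrt d}\sum_{\mathcal I}f_i-\frac1{\sqrt j}\sum_Sf_i\Big)\\&+\Big(\frac1{\sqrt d}-\frac{\sqrt j}{|\mathcal I|}\Big)\sum_{\mathcal I}g_i+\frac1{\sqrt j}\Big(\frac j{|\mathcal I|}\sum_{\mathcal I}g_i-\sum_Sg_i\Big).\end{aligned}$$
The four terms are bounded in absolute value as follows.

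1. The first is at most $\sqrt{h/d}\,|v|$, except with probability $2e^{-h/2}$, by Hoeffding's inequality.
2. The second is at most $2N/\sqrt h$, since $h\le j\le d$.
3. The third is at most $\big||\mathcal I|-m_0\big|\,N/(h\sqrt d)\le3N/h\le N/\sqrt h$, by (9).
4. The fourth is at most $N/\sqrt h$, except with probability $2e^{-h/2}$, by Hoeffding's inequality for sampling without replacement.

Hence Lemma 4 applies with $\eta=4e^{-h/2}$, and $(Q+1)\eta\le1/2$. Moreover,
$$\langle t,\mu\rangle=\frac\alpha{10}\Big(1-\sqrt{j/d}\Big)\ge0.095\,\alpha,\qquad\|\mu\|_0=\alpha\sqrt{h/d}\le0.05\,\alpha.$$
By (5), the error is at least
$$\alpha/25\ge c\sqrt{M(k)/n}.\tag{10}$$
The unconditional probability of this is at least $\frac89\cdot e^{-k/2}\cdot\frac12>e^{-k}=\delta$.

### 3.4 Conclusion

The function $M$ is increasing and $M(2u)\le2M(u)$. So $M(p)\le2M(\max\{w^2,k\})$. If $k\le w^2$, use (8). If $w^2<k\le d$, use (10).

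If $k>d$, then $M(p)\le Ck$. Take the norm $\max\{|v_1|,|v|/\sqrt d\}$, whose width is at most $2$. Consider the laws $N(0,I)$ and $N(\sqrt{k/n}\,e_1,I)$. Their $n$-fold products have Kullback–Leibler divergence $k/2$. By the Bretagnolle–Huber inequality, under one of them the error is at least $\frac12\sqrt{k/n}$ with probability at least $\frac14e^{-k/2}>\delta$. This proves Theorem 1(b). ∎

## 4. Proof of Theorem 2

Let $\Pi$ be Euclidean projection onto $K$. For $\theta\in K$ and any $z$,
$$|\Pi z-\theta|^2\le\langle z-\theta,\Pi z-\theta\rangle\le2\|z-\theta\|_K.\tag{11}$$
Since $K\subseteq B$, the Frank–Wolfe method computes $\Pi z$ within distance $1/10$ using a constant number of queries.

**(a)** Apply Theorem 1(a) to the vectors $y_ix_i/\sigma$ with $\delta=0.1$. For $n\ge C\sigma^2M(w^2)$, this gives $z$ with $\|z-\theta\|_K\le1/32$. By (11), its approximate projection is within $1/4+1/10$ of $\theta$.

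**(b)** Let $\gamma=1/(400w)$. By (11) and Markov's inequality, $|\Pi(\theta+\gamma G)-\theta|\le1/10$ with probability at least $1/2$. The likelihood ratio of $\theta+\gamma G$ to $\gamma G$ has second moment at most $e^{1/\gamma^2}$. Cauchy–Schwarz therefore gives
$$\mathbb P\big(|\Pi(\gamma G)-\theta|\le1/10\big)\ge\tfrac14e^{-1/\gamma^2}.$$

Approximately project $e^{Cw^2}$ independent copies of $\gamma G$. With probability at least $0.95$, one of the resulting candidates $\theta_l\in K$ is within $1/5$ of $\theta$.

From $C\sigma^2w^2$ samples, median-of-means estimates all the numbers $\langle\theta,\theta_l\rangle$ within $1/20$, with probability at least $0.95$. Select the candidate minimizing the estimate of $|\theta_l|^2-2\langle\theta,\theta_l\rangle$. Its squared error is at most $1/25+1/5<1/4$.

**(c)** Let $x$ be a $q$-wise independent sign vector with at most $N=(2d)^q$ values. To construct one, evaluate a random polynomial of degree less than $q$ at $d$ points of a binary field of size less than $2d$, and keep one bit of each value.

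For each $n$-tuple $J$ of support points, let $P_J$ be the orthogonal projection onto their span. Such projections also appear in [FXZT]. Define
$$\|v\|_0=2\sqrt{\frac{10n}d}\,\max_J|P_Jv|+\frac w{4\sqrt d}|v|.$$
Gaussian concentration gives $\mathbb E\max_J|P_JG|\le\sqrt n+\sqrt{2n\log N}$. For $n\le cw\sqrt{d/\log N}$ with $c$ small, we therefore have
$$n\le d/2,\qquad\|v\|_0\le|v|,\qquad\mathbb E\|G\|_0\le w/2.$$

Draw $\theta$ uniformly from the unit sphere. Let $K$ be the set with support function $\max\{\|v\|_0,|\langle\theta,v\rangle|\}$. Then $K\in\mathcal T(w)$ and $\theta\in K$.

Let $P$ be the projection onto the span of the observed $x_i$. Reveal the $x_i$ and $P\theta$ to the algorithm; these determine all the measurements. By Markov's inequality, $|P\theta|^2\le10n/d$ with probability at least $0.9$. Condition on such data.

For fixed $v$, we have $|\langle P\theta,v\rangle|\le\sqrt{10n/d}\,|Pv|$. The vector $\theta-P\theta$ is uniform on a sphere of radius at most one, in a space of dimension at least $d/2$. So
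$$|\langle\theta-P\theta,v\rangle|\le\frac{w|v|}{8\sqrt d}$$
except with probability $2e^{-w^2/256}$.

Apply Lemma 4 with $t=\theta$ and $Q\le e^{w^2/400}$. With total probability at least $0.8$, the output satisfies $|\langle\theta,\hat\theta\rangle|\le|\hat\theta|/2$. Then
$$|\hat\theta-\theta|^2\ge|\hat\theta|^2-|\hat\theta|+1\ge3/4.\qquad∎$$

## 5. Proof of Theorem 3

Clipping covariates is a known device [FWZ, W, SF]. Our observation is that clipping changes $\langle x_i,\theta_*\rangle$ in only $O(s\ell)$ rows. With a Lipschitz loss, the size of those changes does not matter.

Put $\rho=\sqrt{s\ell/n}$ and $\nu(h)=\max\{|h|,\|h\|_1/\sqrt s\}$. Write $\mathbb E_n$ for the empirical average.

**Lemma 5.** Let $\varphi(z)=\varphi(z;x,y)$ be 1-Lipschitz in $z$, with $\varphi(0)=0$. Fix $r>0$. With probability at least $1-e^{-\ell}$,
$$\sup_{\nu(h)\le r}\big|\mathbb E_n\varphi(\langle\tilde x,h\rangle)-\mathbb E\varphi(\langle x,h\rangle)\big|\le C_1\rho r.$$

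*Proof.* Since $\mathbb E|x_j-\tilde x_j|\le1/\tau$ for each coordinate, replacing $x$ by $\tilde x$ in the expectation costs at most $\|h\|_1/\tau\le\rho r$.

Let $W=\sum_i\varepsilon_i\tilde x_i$, with independent random signs $\varepsilon_i$. By symmetrization and contraction, the $L_\ell$ norm of the centered supremum is at most $4r/n$ times that of $\sup_{\nu(h)\le1}\langle W,h\rangle$.

Hölder's inequality and interpolation between $\ell_1$ and $\ell_2$ give
$$\sup_{\nu(h)\le1}\langle W,h\rangle\le s^{1/2-1/\ell}\Big(\sum_j|W_j|^\ell\Big)^{1/\ell}.$$
By Bernstein's inequality, each $W_j$ has $L_\ell$ norm at most $C(\sqrt{n\ell}+\tau\ell)=2C\sqrt{n\ell}$. Since $(d/s)^{1/\ell}\le e$, the centered supremum has $L_\ell$ norm at most $C\rho r$. Markov's inequality finishes the proof. ∎

Let $\Delta(h)$ be the change in the empirical loss in (1) when $\theta_*$ is replaced by $\theta_*+h$. We claim that
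$$\Delta(h)\ge\mathcal E(h)-C_0\rho r\qquad\text{whenever }\nu(h)=r.\tag{12}$$

**Proof of (12) in case (b), for fixed $r$.** Apply Lemma 5 to
$$\varphi(z)=L(\langle\tilde x,\theta_*\rangle+z,y)-L(\langle\tilde x,\theta_*\rangle,y).$$
The quantity $\varphi(\langle x,h\rangle)$ equals the true excess loss unless a coordinate in the support of $\theta_*$ is clipped. That event has probability at most $s/\tau^2=\rho^2$. Both quantities are bounded by $|\langle x,h\rangle|$. By Cauchy–Schwarz, their expectations differ by at most $2\rho r$.

**Proof of (12) in case (a), for all $r$ and all $\theta_*$ at once.** Here $\mathcal E(h)=\mathbb E|\langle x,h\rangle|\ge\beta|h|$.

The number $N_j$ of clipped entries in column $j$ is binomial with mean at most $\ell$. So its $L_\ell$ norm is at most $C\ell$. By Hölder's and Markov's inequalities, with probability at least $1-e^{-\ell}$,
$$\max_{|S|\le s}\sum_{j\in S}N_j\le s^{1-1/\ell}\Big(\sum_jN_j^\ell\Big)^{1/\ell}\le Cs\ell.$$
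On this event, for every $s$-sparse $\theta_*$, the set $A=\{i:y_i\ne\langle\tilde x_i,\theta_*\rangle\}$ has at most $C\rho^2n$ elements. By the triangle inequality,
$$\Delta(h)\ge\mathbb E_n|\langle\tilde x,h\rangle|-\frac2n\sum_{i\in A}|\langle\tilde x_i,h\rangle|.$$

The right side is homogeneous in $h$, so assume $\nu(h)=1$. Lemma 5 with $\varphi(z)=|z|$ bounds the first term below by $\mathcal E(h)-C_1\rho$. Lemma 5 with $\varphi(z)=(|z|-1/\rho)_+\le\rho z^2$ gives
$$\frac1n\sum_{i\in A}|\langle\tilde x_i,h\rangle|\le\frac{|A|}{n\rho}+\mathbb E_n\big(|\langle\tilde x,h\rangle|-1/\rho\big)_+\le C\rho.$$
This proves (12) with probability at least $1-3e^{-\ell}$.

**Conclusion.** Sparsity gives $\|\theta_*+h\|_1-\|\theta_*\|_1\ge\|h\|_1-2\sqrt s\,|h|$. So on the sphere $\nu(h)=r$, the objective in (1) increases by at least
$$\mathcal E(h)-C_0\rho r+2C_0\rho\big(\|h\|_1/\sqrt s-2|h|\big).$$

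* If $|h|\le r/5$, then $\|h\|_1=r\sqrt s$, and the increase is positive.
* If $|h|>r/5$, the increase is at least $\mathcal E(h)-5C_0\rho r$. The hypothesis on $n$ ensures $\beta>25C_0\rho$. So the increase is positive for every $r>0$ in case (a), and for $r=126\,C_0\sigma\rho/\beta$ in case (b).

By convexity, every minimizer satisfies $\nu(\hat\theta-\theta_*)<r$. This proves both parts. ∎

## References

[ACHLZ] I. Aden-Ali, Y. Cherapanamjeri, M. M. Høgsgaard, K. G. Larsen, N. Zhivotovskiy. Phase transitions in heavy-tailed mean estimation under $\ell_p$ norms. arXiv:2611.20176.

[BLM] S. Boucheron, G. Lugosi, P. Massart. *Concentration Inequalities.* Oxford, 2013.

[BM1] D. Bartl, S. Mendelson. Uniform mean estimation via generic chaining. arXiv:2502.15116.

[BM2] D. Bartl, S. Mendelson. Do we really need the Rademacher complexities? arXiv:2502.15118.

[CHKRT] Y. Cherapanamjeri, S. B. Hopkins, T. Kathuria, P. Raghavendra, N. Tripuraneni. Algorithms for heavy-tailed statistics: regression, covariance estimation, and beyond. STOC 2020.

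[DKKLMS] I. Diakonikolas, G. Kamath, D. Kane, J. Li, A. Moitra, A. Stewart. Robust estimators in high dimensions without the computational intractability. FOCS 2016.

[DKP] I. Diakonikolas, D. Kane, A. Pensia. Outlier robust mean estimation with subgaussian rates via stability. NeurIPS 2020.

[DL1] J. Depersin, G. Lecué. Optimal robust mean and location estimation via convex programs with respect to any pseudo-norms. *Probab. Theory Relat. Fields*, 2022.

[DL2] J. Depersin, G. Lecué. Robust sub-Gaussian estimation of a mean vector in nearly linear time. *Ann. Statist.*, 2022.

[FWZ] J. Fan, W. Wang, Z. Zhu. A shrinkage principle for heavy-tailed data. arXiv:1603.08315.

[FXZT] S. Fu, H. Xu, Q. Zhang, D. Tao. Restricted eigenvalues beyond Gaussian width: threshold occupancy under heavy tails. arXiv:2609.03504.

[GLS] M. Grötschel, L. Lovász, A. Schrijver. *Geometric Algorithms and Combinatorial Optimization.* Springer, 1988.

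[H] S. B. Hopkins. Mean estimation with sub-Gaussian rates in polynomial time. *Ann. Statist.*, 2020.

[HLZ] S. B. Hopkins, J. Li, F. Zhang. Robust and heavy-tailed mean estimation made simple, via regret minimization. NeurIPS 2020.

[LeM] G. Lecué, S. Mendelson. Sparse recovery under weak moment assumptions. *J. Eur. Math. Soc.*, 2017.

[LM1] G. Lugosi, S. Mendelson. Sub-Gaussian estimators of the mean of a random vector. *Ann. Statist.*, 2019.

[LM2] G. Lugosi, S. Mendelson. Near-optimal mean estimators with respect to general norms. *Probab. Theory Relat. Fields*, 2019.

[SF] T. Sasai, H. Fujisawa. Sparse linear regression when noises and covariates are heavy-tailed and contaminated by outliers. arXiv:2408.01336.

[T] M. Talagrand. *Upper and Lower Bounds for Stochastic Processes.* Springer, 2014.

[W] X. Wei. High dimensional estimation under weak moment assumptions: structured recovery and matrix estimation. PhD thesis, University of Southern California. arXiv:2003.02468.
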